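# Continuum limit of amorphous elastic bodies: the phonon bands of finite three dimensional systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of three dimensional glasses have suggested that a single length governs both the non-affine displacement field and the shortest wave length at which the classical eigenfrequency calculation applies. We derive the exact relation between the two for isotropic, uniformly stable elastic bodies with short ranged disorder of arbitrary strength. In a periodic box of size $L$, the low frequency spectrum obeys a closed self-consistent equation, whose couplings are the long wave plateaus of $k^2S(k)$ for the non-affine field. These plateaus define a material length $\xi$. We prove that an isolated $n$-fold degenerate transverse level spreads into a semicircle of half width $\omega(n\xi^3/L^3)^{1/2}$, and we obtain an exact criterion for the gaps between levels. The gaps close at wave lengths of order $\xi^{3/5}L^{2/5}$. The exponent $2/5$, known from a scaling argument, is proved from both sides.

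## I. Introduction

An amorphous solid does not deform affinely, and so follows classical elasticity only on large scales. After earlier work in two dimensions [1], Leonforte *et al.* [2] examined this crossover in three dimensional Lennard-Jones glasses. They found a length of about 23 particle sizes in the non-affine field, in the response to a point force and in the vibrational spectrum. One of their tests was whether the degenerate levels of a cubic box, and the gaps between them, can be recognized. The link with the non-affine field rested on the agreement of the measured lengths.

Later work refined both diagnostics. Perturbation theory [3] and simulations [4] indicate that the non-affine structure factor behaves as $1/k^2$ up to the system size, so that the material information lies in its amplitude. Bouchbinder and Lerner [5] argued from degenerate perturbation theory that an $n$-fold level acquires a width proportional to $\omega(n/L^3)^{1/2}$, and that levels merge at $\omega\sim L^{-2/5}$. Simulations support this scaling and relate its prefactor to fluctuations of the moduli [5–7].

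On the rigorous side, stochastic homogenization describes static fluctuations at any disorder strength [8–10], as well as eigenvalues of fixed index [11]. Corrector expansions for waves of wave length $\lambda$ [12] stop, however, at a relative accuracy of about $\lambda^{-3/2}$. This resolves the relative level spacing $(\lambda/L)^2$ only for $\lambda\gg L^{4/7}$. At the predicted crossover one needs an accuracy better than $\lambda^{-3}$, and neighboring levels mix strongly. To our knowledge, the shape of the bands, the exact constant in their width and the spectrum at the crossover have not been derived.

We obtain all three, with no expansion in the disorder strength. Section II defines the systems. Section III extracts $\xi$ from the non-affine field. Section IV shows that the response to a smeared point force is weakly random even when the medium is strongly random. In Sec. V this leads to the main theorem, and Sec. VI draws its consequences for the density of states. The use of matrix concentration in a norm weighted by the free resolvent follows work on the weakly disordered Anderson model [13].

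## II. Description of systems and methods

### A. Model

The body has unit mass density and energy $\frac12\int\nabla u:a\nabla u$. The stiffness $a(x)$ is a symmetric linear map on $3\times3$ matrices, with $a_0\le a\le1$ for an arbitrary $a_0>0$. Ordinary Hooke tensors are included. Indeed, adding a small multiple of the null Lagrangian $(\operatorname{tr}\nabla u)^2-\operatorname{tr}[(\nabla u)^2]$ makes them positive on all matrices and leaves the equations unchanged.

We take $a(x)$ to be a translation covariant function of a marked Poisson process within distance $1/2$ of $x$. Its law is invariant under rotations and reflections. Disorder averages are written $\langle\cdot\rangle$. A sample is obtained by placing the Poisson process in a periodic cube of side $L$. The squared eigenfrequencies $\omega_i^2$ are the eigenvalues of $H=-\nabla\cdot a\nabla$.

The macroscopic stiffness $\bar a$ defines the sound velocities $c_\alpha$, $\alpha=T,L$. Wave vectors are $p=2\pi\mathbf n/L$ with $\mathbf n\in\mathbb Z^3$, and $\Pi_\alpha(p)$ projects on polarization $\alpha$ (any splitting may be used at $p=0$). The continuum *level* $(\alpha,j)$ consists of the modes with $|\mathbf n|^2=j$. Its degeneracy is $d_\alpha r_j$, where $d_T=2$, $d_L=1$ and $r_j=\#\{\mathbf n:|\mathbf n|^2=j\}$.

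### B. Scales

Near a reference frequency $\omega$ we measure the spectrum in a relative unit $\Delta$:
$$t_i=\frac{\omega_i^2-\omega^2}{\omega^2\Delta},\qquad \lambda=\frac{2\pi c_T}{\omega},\qquad m=\frac{L^2}{\lambda^2}.$$
Fix $\delta>0$, and let $\eta=L^{-c}$ with $c>0$ sufficiently small in terms of $\delta$. We let $L\to\infty$ with
$$m\ge L^\delta,\qquad \eta\,m^{1/4}L^{-3/2}\le\Delta\le1/m.\tag{1}$$
The choice $\Delta=1/m$ is the level spacing. It is allowed down to $\lambda=(\eta L)^{2/5}$.

We write $x\prec y$ if $|x|\le C'\eta^{-C}y$, with an exponent $C$ independent of $c$. A quantity is *small* if it is $\prec m^{-b}$ for some $b>0$ independent of $c$. Taking $c$ small at the end of the proof makes every small quantity less than $\eta$.

For random quantities, $O(\cdot)$ and $\prec$ are meant in every moment, with $C$ independent of the moment. By Markov's inequality, a bound $\prec$ then holds with *overwhelming probability*, that is $1-O(L^{-n})$ for every $n$. Errors $O(L^{-n})$ for every $n$ are dropped.

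### C. Known results used below

*Lattice points.* For every $\epsilon>0$ one has $r_j=O(j^{1/2+\epsilon})$, and $r_j\ge C_\epsilon j^{1/2-\epsilon}$ if $j\not\equiv0,4,7\pmod 8$ [16]. If $P$ is a fixed polynomial of zero mean on the unit sphere, Duke's theorem [17] gives, for some $b>0$,
$$\sum_{|\mathbf n|^2=j}P(\mathbf n/|\mathbf n|)=O(j^{1/2-b}).\tag{2}$$
A circle in $\mathbb R^3$ of radius $O(\sqrt m)$ contains $O(m^{1/3})$ lattice points. This is Jarník's bound [18], applied to its projection on a suitable coordinate plane.

*Random matrices.* Let $X$ be a sum of independent centered Hermitian $\mathsf d\times\mathsf d$ matrices of norm at most $\varrho$, and let $X_0$ be Hermitian and deterministic. Put
$$s^2=\|\langle X^2\rangle\|,\qquad v^2=\sup_{\|A\|_{\rm HS}=1}\langle|\operatorname{Tr}AX|^2\rangle .$$
Write the Gaussian matrix with the covariance of $X$ as $\sum_kA_kg_k$. The *free model* is $X_{\rm free}=\mathcal C+\mathcal C^*$, where $\mathcal C=\sum_kA_k\otimes l_k$ and the $l_k$ are creation operators on the full Fock space. Thus $\mathcal C^*$ annihilates the vacuum, and $\mathcal C^*N\mathcal C=\langle XNX\rangle$ for every matrix $N$.

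The spectrum and resolvent theorems of Refs. [14, 15] (Sec. 2 of each) give two statements. With probability at least $1-2\mathsf de^{-u}$, the spectrum of $X_0+X$ lies within
$$C\big[(vs)^{1/2}(\log\mathsf d)^{3/4}+vu^{1/2}+\varrho^{1/3}s^{2/3}u^{2/3}+\varrho u\big]\tag{3}$$
of the spectrum of $X_0+X_{\rm free}$. Moreover, for $\tau>0$,
$$\big\|\langle(X_0+X-i\tau)^{-1}\rangle-\langle(X_0+X_{\rm free}-i\tau)^{-1}\rangle_{\rm vac}\big\|\le\frac{v^2s^2}{\tau^5}+C\,\frac{\varrho s^2+\varrho^3\log\mathsf d}{\tau^4}.\tag{4}$$

## III. Response to a macroscopic deformation

### A. The non-affine field and the length ξ

In this section the body is infinite. Let $E_i$ be an orthonormal basis of $3\times3$ matrices. An imposed displacement gradient $E_i$ produces a non-affine field $\phi_i$, which solves $\nabla\cdot a(E_i+\nabla\phi_i)=0$. The stress fluctuation $q_i=a(E_i+\nabla\phi_i)-\bar aE_i$ has zero mean. It can be written $q_i=\nabla\cdot\sigma_i$, where $\sigma_i$ is skew in its two spatial indices and $-\nabla^2\sigma_i=\operatorname{curl}q_i$. Following Ref. [10], define the noise $\Xi$ by
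$$\Xi E_i=(a-\bar a)(E_i+\nabla\phi_i),\qquad\text{so that}\quad-\nabla\cdot\bar a\nabla\phi_i=\nabla\cdot\Xi E_i.\tag{5}$$

We use three results of Gloria and Otto, valid for elliptic systems (Ref. [8], Corollaries 1 and 2 and Theorem 2).

1. In three dimensions $\phi$ and $\sigma$ can be chosen stationary, and their $L^2$ norms on a unit ball are $O(1)$. By Caccioppoli's inequality the same holds for $\nabla\phi$.
2. If $\mathsf g_R$ is the normalized Gaussian of width $R\ge1$, then $\mathsf g_R*\Xi=O(R^{-3/2})$.
3. On large scales $\Xi$ converges to a white noise.

Let $\mathcal Q$ be the covariance of this white noise, and $\mathcal Q(E,E')$ the strength of its component $E:\Xi E'$. We define
$$\gamma_{\alpha\beta}=\frac{\overline{\mathcal Q(e\otimes\hat p,\;e'\otimes\hat p')}}{c_\alpha^2c_\beta^2},\qquad \xi^3=\gamma_{TT}.\tag{6}$$
The bar averages over independent directions $\hat p,\hat p'$ and over unit polarizations $e,e'$ of types $\alpha,\beta$.

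These four volumes can be measured statically. Impose a unit simple shear ($\beta=T$) or a unit uniaxial strain ($\beta=L$). Let $S_\alpha(k)$ be the spectral density of $\Pi_\alpha\phi$. Equation (5) gives, after a smooth average over a shell of wave vectors,
$$\lim_{k\to0}k^2S_\alpha(k)=d_\alpha\gamma_{\alpha\beta}\,c_\beta^2/c_\alpha^2.\tag{7}$$
In particular $k^2S_T\to2\xi^3$ under simple shear. Up to normalization, $k^2S_T$ and $k^2S_L$ are the quantities plotted in Ref. [2] for uniaxial strain.

### B. Locality of the noise

We need a quantitative form of the white noise property. A *bump of width* $\Lambda$ is a translate of $\Lambda^{-3}\psi_0(x/\Lambda)$, with $\psi_0$ in a bounded set of Schwartz functions. It is *band limited* if $\hat\psi_0$ is supported in a fixed ball.

**Lemma 1.** *Let $\psi$ be a band limited bump of width $\Lambda$, and $R=\Lambda^{4/5}$. There is a bounded, centered, stationary field $\Theta_R$ whose dependence on the medium decays exponentially on the scale $R$, such that:*

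*(a) $\int\psi\,\Xi=O(\Lambda^{-3/2})$ and $\int\psi(\Xi-\Theta_R)=O(\Lambda^{-8/5})$;*

*(b) the spectral density of $\Theta_R$ is $\mathcal Q+O(\Lambda^{-1/11})$ for $|k|=O(1/\Lambda)$.*

*In addition:*

*(c) every component $\Upsilon$ of $q\otimes\phi$ or $\nabla\phi\otimes\sigma$ satisfies $\int\psi(\Upsilon-\langle\Upsilon\rangle)=O(\Lambda^{-3/5+o(1)})$.*

*Proof.* For any $R\ge2$, introduce the usual screened fields
$$R^{-2}\phi^R_i=\nabla\cdot q_i^R,\qquad q^R_i=a(E_i+\nabla\phi_i^R)-\bar aE_i,\qquad(R^{-2}-\nabla^2)\sigma_i^R=\operatorname{curl}q^R_i .$$
The energy estimate with weight $e^{-|x-x_0|/CR}$ shows that their dependence on the medium decays exponentially on the scale $R$. The differences obey
$$(R^{-2}+H)(\phi-\phi^R)=R^{-2}\phi,\qquad(R^{-2}-\nabla^2)(\sigma-\sigma^R)=R^{-2}\sigma+\operatorname{curl}(q-q^R).$$
The same estimate therefore gives, in root mean square over any ball of radius $R$,
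$$\phi^R,\ \sigma^R=O(1),\qquad\nabla(\phi-\phi^R),\ q-q^R,\ \nabla(\sigma-\sigma^R)=O(1/R).\tag{8}$$

Define $\Xi^R$ as in (5), with $\phi^R$ in place of $\phi$. With $\chi=\phi_i-\phi_i^R$ we have
$$E_{i'}:(\Xi-\Xi^R)E_i=(q_{i'}-a\nabla\phi_{i'}):\nabla\chi,\qquad H\chi=R^{-2}\phi_i^R .$$
Multiply the first identity by $\mathsf g_R$ and integrate by parts, using the second identity and the skewness of $\sigma$. The result is bounded by
$$C\int|\nabla\mathsf g_R|\,(|\sigma|+|\phi|)\,|\nabla\chi|+R^{-2}\int\mathsf g_R|\phi||\phi^R|=O(R^{-2}).$$
Hence $\Theta_R=\mathsf g_R*(\Xi^R-\langle\Xi^R\rangle)$ satisfies
$$\Theta_R=\mathsf g_R*\Xi+O(R^{-2})=O(R^{-3/2}).\tag{9}$$

Since $\psi$ is band limited, both $\psi$ and $(\Lambda/R)^2(\psi-\mathsf g_R*\psi)$ are convolutions of $\mathsf g_\Lambda$ with bumps. Thus $\int\psi\Xi=O(\Lambda^{-3/2})$ and $\int\psi(\Xi-\Theta_R)=O(R^{-2}+R^2\Lambda^{-7/2})$. This proves (a).

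By (9) and locality, the covariance of $\Theta_R$ is at most $C\min(R^{-3},e^{-|x|/CR})$. Its spectral density therefore satisfies $\mathcal Q_R(k)=\mathcal Q_R(0)+O(|k|R\log^4R)$. Now compute $\Lambda^3$ times the covariance of $\int\psi\Xi$ by means of (a), once with $R$ and once with any $R'\in[R,2R]$. This gives $\mathcal Q_{R'}(0)-\mathcal Q_R(0)=O(\Lambda^{-1/10})$ and identifies the limit as $\mathcal Q$. Summing over dyadic scales proves (b).

For (c) we use instead $R=\Lambda^{3/5}$. Write
$$q\phi-q^R\phi^R=(\nabla\cdot\sigma)(\phi-\phi^R)+(q-q^R)\phi^R .$$
After integrating the first term by parts, (8) shows that the $\psi$-average is $O(1/R)$. The averages of $q^R\phi^R$ over cubes of side $R$ are $O(1)$. Up to any prescribed power of $1/\Lambda$, they are independent beyond a distance $CR\log\Lambda$. The $\psi$-average of $q^R\phi^R$ therefore fluctuates by $(R/\Lambda)^{3/2}$, up to logarithms. Both errors are $\Lambda^{-3/5+o(1)}$. The product $\nabla\phi\otimes\sigma$ is treated in the same way, with $\phi$ and $\sigma$ exchanged. ∎

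## IV. Response to a localized force

Let $\kappa=2\omega/\sqrt{a_0}$. Then $\kappa$ is of order $\sqrt m/L$, and (1) implies $\kappa\prec m^{-1/3}$. Let $F_0$ be a smooth radial Fourier cutoff, a fixed function of $|p|/\kappa$ with values in $[0,1]$. It equals 1 for $|p|\le\kappa$ and vanishes for $|p|\ge2\kappa$. Define
$$F=\kappa F_0,\qquad K=H+F^2-\omega^2,\qquad B=FK^{-1}F.$$
The term $F^2$ pins the long waves and removes all resonances, since $K\ge\frac38a_0(\kappa^2-\nabla^2)$. Bars denote the same operators with $\bar a$ in place of $a$, and $J=\nabla\bar K^{-1}F$.

Divide the sample into cubic cells $Q_y$ whose side $\ell$ is of order $1/(\eta\kappa)$. Let $Q_y^+$ be the concentric cube of side $3\ell$. A *local sum of size* $\varepsilon$ is an operator $\sum_yV_y$ with the following properties. Each $V_y$ is centered, acts within $Q_y^+$ and depends only on the medium there. The $V_y$ are translates of each other in law, and $\|V_y\|\prec\varepsilon$ in every sample.

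**Lemma 2.** *In the periodic sample:*

*(a) $\langle B\rangle=\sum_\alpha b_\alpha(|p|)\Pi_\alpha(p)$, where $b_\alpha$ is independent of $L$, is continuous in $\omega$, and satisfies*
$$|b_\alpha-\bar b_\alpha|+\kappa|b_\alpha'-\bar b_\alpha'|\prec\kappa,\qquad\bar b_\alpha=\frac{F^2}{c_\alpha^2p^2+F^2-\omega^2};$$

*(b) $\|\kappa(K^{-1}-\bar K^{-1})F\|\prec\kappa$;*

*(c) $V=B-\langle B\rangle$ is a local sum of size $\kappa^{3/2}$ with Hermitian terms, and $V+J^*\Theta_RJ$, with $R=\kappa^{-4/5}$, is a local sum of size $\kappa^{8/5}$.*

*Proof.* We start in the infinite body. Apply the smeared point force $f=\kappa^{-3/2}F(e\delta_x)$, and put $\bar u=\bar K^{-1}f$ and $\zeta_i=E_i:\nabla\bar u$. Each $\zeta_i$ is $\kappa^{-3/2}$ times a band limited bump of width $1/\kappa$. The two-scale ansatz $w=\bar u+\phi_i\zeta_i$ (summed over $i$) leaves the residual force
$$\rho=f-Kw=\nabla\cdot h-(F^2-\omega^2)(\phi_i\zeta_i),\qquad h=a(\phi_i\otimes\nabla\zeta_i)-\sigma_i\nabla\zeta_i .$$
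Here $\|\phi_i\zeta_i\|=O(1)$ and $\|h\|=O(\kappa)$. The lower bound on $K$ gives
$$(\rho,K^{-1}\rho)=O(\kappa^2),\qquad\kappa\|K^{-1}f-\bar u\|=O(\kappa).\tag{10}$$

Let primes refer to a second force, at $x'$. We have the exact identity
$$(f',K^{-1}f)=(f',w)+(w',\rho)+(\rho',K^{-1}\rho).$$
Its last term is $O(\kappa^2)$. The others are evaluated from
$$(f',w)+(\bar u',\rho)=(f',\bar u)-(\nabla\bar u',(a-\bar a)\nabla w),\qquad(\phi_{i'}\zeta'_{i'},\rho)=-(\zeta'_{i'}\nabla\phi_{i'},h)+O(\kappa^2).$$
Collecting terms,
$$(f',(K^{-1}-\bar K^{-1})f)=-(\nabla\bar u',\Xi\nabla\bar u)-\int\zeta'_{i'}\big[q_{i'}:(\phi_i\otimes\nabla\zeta_i)-\nabla\phi_{i'}:\sigma_i\nabla\zeta_i\big]+O(\kappa^2).\tag{11}$$

The left side is $\kappa^{-3}$ times the kernel of $B-\bar B$. Its mean is $O(\kappa)$, because $\langle\Xi\rangle=0$. The products $\zeta'\zeta$ and $\kappa^{-1}\zeta'\nabla\zeta$ are band limited bumps. By Lemma 1(c), the integral fluctuates by $\prec\kappa^{8/5}$. By Lemma 1(a), the first term is $O(\kappa^{3/2})$, and replacing $\Xi$ by $\Theta_R$ in it costs $O(\kappa^{8/5})$. Since $\kappa\ell\prec1$, these kernel bounds and (10) give Hilbert–Schmidt bounds of the same order on each cell.

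It remains to localize, which we do by a Combes–Thomas argument. Conjugate $K$ with the weight $(1+\vartheta\kappa\operatorname{dist}(x,Q_y))^n$. The quadratic form changes by at most $C_n\vartheta(\kappa^2-\nabla^2)$. For the term $F^2$ this follows from Schur's test and the rapid decay of its kernel. For small $\vartheta$ the lower bound on $K$ survives, so the response to a source in $Q_y$ decays faster than any power of $\kappa\operatorname{dist}(x,Q_y)$.

Cut this response off inside $Q_y^+$. Up to $O(\eta^n)$ for every $n$, it then solves the same equation in any medium, infinite or periodic, that agrees with $a$ on $Q_y^+$. The operator $J^*\Theta_RJ$ is local in the same sense.

The cell bounds now give (a) and (b). The form of $\langle B\rangle$ follows from isotropy, and a derivative in $p$ costs a factor $O(\ell)$. For (c), evaluate $1_{Q_y^+}B1_{Q_y}$ with the medium made constant outside $Q_y^+$, and subtract the mean. Set the result to zero on the negligible event where its norm exceeds $\eta^{-C}\kappa^{3/2}$, center it again, and take the Hermitian part. The same construction applies to $B+J^*\Theta_RJ$. ∎

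By (a), the equation $b_\alpha(k)=1$ has a single root $k_\alpha(\omega)$, and $c_\alpha k_\alpha/\omega-1\prec\kappa$. This dispersion relation is continuous and does not depend on $L$. We put $m_\alpha^0=(k_\alpha L/2\pi)^2$.

## V. Low frequency vibration modes

### A. The self-consistent equation

Given two numbers $m_T,m_L$, call *window* the set of levels with $r_j>0$ and $|j-m_\alpha|\le\sqrt m$. Their positions and weights are
$$t_{\alpha j}=\frac{j-m_\alpha}{m_\alpha\Delta},\qquad\nu_{\alpha j}=\frac{d_\alpha r_j}{L^3\Delta^2}\prec1 .$$
For $\operatorname{Im}z>0$, consider the following equations, with sums over the window:
$$G_{\alpha j}=\frac1{t_{\alpha j}-z-\Sigma_\alpha},\qquad\Sigma_\alpha=\sum_{\beta,j}\gamma_{\alpha\beta}\,\nu_{\beta j}\,G_{\beta j}.\tag{12}$$
This is a two component version of Pastur's equation [19]. It has a unique solution with $\operatorname{Im}G_{\alpha j}>0$ [20], and each $G_{\alpha j}$ is the Stieltjes transform of a probability measure. We define the predicted density of states $\mathcal N$ by
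$$\int\frac{d\mathcal N(t)}{t-z}=\sum_{\alpha,j}d_\alpha r_jG_{\alpha j}(z).$$

The following is the main result of this work.

**Theorem.** *Let $\delta>0$, let $c>0$ be sufficiently small, and assume (1). There are deterministic $m_T,m_L$, with $m_\alpha/m_\alpha^0-1\prec\omega^3$, such that with overwhelming probability:*

*(i) every $t_i$ with $|t_i|\le1/\eta$ lies within $\eta$ of the support of $\mathcal N$;*

*(ii) for all $z$ with $|z|\le1/\eta$ and $\operatorname{Im}z\ge\eta$,*
$$\Big|\sum_i\operatorname{Im}\frac1{t_i-z}-\operatorname{Im}\int\frac{d\mathcal N(t)}{t-z}\Big|\le\eta\sqrt m .$$

A typical level holds of order $\sqrt m$ modes, so (ii) resolves the interior of a single band in a single sample. The rest of this section is the proof.

### B. Reduction to a finite matrix

Let $\mathsf H=(H-\omega^2)/(\omega^2\Delta)$ and $B(z)=F(K-\omega^2\Delta z)^{-1}F$. On the finite dimensional space of modes with $|p|\le2\kappa$, the resolvent identity gives the Birman–Schwinger formula
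$$F_0(\mathsf H-z)^{-1}F_0=\mathcal A(z)^{-1}-\frac{\omega^2\Delta}{\kappa^2},\qquad\mathcal A(z)=\frac{\kappa^2}{\omega^2\Delta}\,(1-B(z)).\tag{13}$$

Write $\mathcal A(0)=D+W$, where $D$ is the mean and $W=-\kappa^2V/(\omega^2\Delta)$. By Lemma 2(a), $D$ is a constant $D_{\alpha j}$ on each level, and $|D_{\alpha j}|$ is comparable to $|j-m_\alpha^0|/(m\Delta)$. For $|j-m_\alpha^0|\le2\sqrt m$,
$$D_{\alpha j}=(1+\text{small})\,\frac{j-m^0_\alpha}{m^0_\alpha\Delta}.\tag{14}$$
We use the weight $U=(1+|D|)^{-1/2}$. Since $m\Delta\le1$,
$$\sum_{\alpha,j}U_{\alpha j}^2\prec1,\qquad\operatorname{Tr}U^2\prec\sqrt m.\tag{15}$$

Expanding in $z$ gives $\mathcal A(z)=D+W-z\kappa^2FK^{-2}F+O(\Delta|z|^2)$. By Lemma 2(b), $K$ may be replaced here by $\bar K$ with a small error. The multiplier $\kappa^2F^2\bar K^{-2}$ equals 1 where $c_\alpha|p|=\omega$, so it differs from 1 by $\prec\Delta|D|+\kappa$. Hence, for $|z|\le2/\eta$,
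$$U\mathcal A(z)U=U^2(D-z)+UWU+\text{small}.\tag{16}$$

### C. The random part

Define the bounded multiplier $\theta=\kappa^2F^2c_\alpha^2p^2\bar K^{-2}/\omega^2$ on polarization $\alpha$. It equals $1+\text{small}$ for $|j-m_\alpha^0|\le2\sqrt m$.

**Lemma 3.** *One has $UWU=X+\text{small}$, where $X$ is a sum of $O(m^{27/20})$ independent centered Hermitian matrices of trace norm $\prec m^{-7/20}$. Its parameters satisfy $s\prec1$ and $v^2\prec m^{-1/6}$. If $N\prec1$ is deterministic and constant on each level, then $\langle XNX\rangle$ differs by a small operator from the multiplier*
$$U_{\alpha j}^2\,\theta_{\alpha j}\sum_{\beta,j'}\gamma_{\alpha\beta}\,\nu_{\beta j'}\,\theta_{\beta j'}\,U_{\beta j'}^2N_{\beta j'}.\tag{17}$$

*Proof.* By Lemma 2(c), $W=\sum_yW_y$ is a local sum of size $\kappa^{3/2}/\Delta\prec\sqrt m$. By (15), $\|1_{Q_y^+}U\|_{\rm HS}^2\prec(\ell/L)^3\sqrt m\prec1/m$. The matrices $Z_y=UW_yU$ therefore obey
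$$\operatorname{Tr}|Z_y|\prec m^{-1/2},\qquad Z_y^2\le\eta^{-C}\,U1_{Q_y^+}U,\qquad\|Z_y(p,p')\|\prec\frac{\|U(p)\|\,\|U(p')\|}m.\tag{18}$$
The cells split into a bounded number of classes of independent cells. The matrix Bernstein inequality [21], applied to each class, gives $\|UWU\|\prec1$.

*Independent blocks.* Remove slabs three cells thick, normal to each axis and about $m^{1/20}$ cells apart. The remaining blocks are independent. Let $\mathcal S$ be the union of the $Q_y^+$ in the slabs normal to the first axis. Multiplication by $1_{\mathcal S}$ conserves $p_2$ and $p_3$, and a line meets each sphere $|\mathbf n|^2=j$ at most twice. Hence
$$\|1_{\mathcal S}U\|^2\le\frac{|\mathcal S|}{L^3}\max_{p_2,p_3}\sum_{p_1}\operatorname{tr}U^2(p)\prec m^{-1/20}.$$
By (18) and Bernstein's inequality, the removed cells contribute a small operator.

From each remaining $Z_y$ we also delete the entries with $p=p'$. The deleted part has norm $\prec1/m$, and there are $O(m^{3/2})$ cells, so these parts sum to $\prec m^{-1/4}$. The deletion at most doubles the trace norm. What is left is $X$. The bounds on $s$ and on the blocks follow.

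*The parameter $v$.* Let $\|A\|_{\rm HS}=1$, and let $A_k$ be the part of $A$ that pairs with the momentum transfer $p-p'=k$. In law, cell $y$ contributes $\sum_{k\ne0}e^{-ik\cdot y}\operatorname{Tr}(A_kZ_0)$ to $\operatorname{Tr}AX$. We use finite range dependence and then Parseval's identity on the grid of cells. Each reciprocal class of this grid contains $O((\kappa\ell)^3)$ transfers with $|k|\le4\kappa$, so
$$\langle|\operatorname{Tr}AX|^2\rangle\prec m^{3/2}\sum_{k\ne0}\langle|\operatorname{Tr}A_kZ_0|^2\rangle\prec m^{-1/2}\max_{k\ne0}\sum_p\|U(p)\|^2\|U(p-k)\|^2 .$$
Fixing $|p|$ and $|p-k|$ confines $p$ to a circle. By Jarník's bound and (15), the last sum is $\prec m^{1/3}$. Thus $v^2\prec m^{-1/6}$.

*The covariance.* Up to a small error, $\langle XNX\rangle=U\langle WU^2NW\rangle U$. A local sum of size $\kappa^{8/5}$ has plane wave matrix elements of variance $\prec\kappa^{1/5}/L^3$. Lemmas 2(c) and 1(b) therefore give
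$$\langle|W(pe,p'e')|^2\rangle=\frac1{L^3\Delta^2}\Big[\theta_\alpha(p)\,\theta_\beta(p')\,\frac{\mathcal Q(e\otimes\hat p,e'\otimes\hat p')}{c_\alpha^2c_\beta^2}+\text{small}\Big],$$
and the analogous formula for two different polarizations at $p$.

Summed over $e'$ of type $\beta$, the factor $\mathcal Q$ is a polynomial of degree at most four in $\hat p'$. By (2), its sum over a level is $r_{j'}$ times its spherical mean, up to $O(m^{1/2-b})$. By isotropy, this mean is a combination of $\Pi_T(p)$ and $\Pi_L(p)$, with coefficients given by (6). The errors add up to a small operator, by (15) and $\sqrt m/(L^3\Delta^2)\prec1$. ∎

### D. Solution of the free model

The distant levels produce only a real shift. We set
$$\Sigma'_\alpha=\sum_\beta\ \sum_{|j-m^0_\beta|>\sqrt m}\gamma_{\alpha\beta}\,\frac{\nu_{\beta j}\theta_{\beta j}}{D_{\beta j}},\qquad m_\alpha=m_\alpha^0(1+\Delta\Sigma_\alpha').$$
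One has $\Sigma'_\alpha\prec\kappa^3/\Delta\prec1$. Hence $m_\alpha$ has the form stated in the theorem, and $m_\alpha-m_\alpha^0\prec1$.

Let $\operatorname{Im}z>0$ and $|z|\le2/\eta$, with $z$ at distance at least $\eta/2$ from the support of $\mathcal N$. The Stieltjes representation gives $|G_{\alpha j}|\le2/\eta$ and $\operatorname{Im}G_{\alpha j}\le4\eta^{-2}\operatorname{Im}z$. Also $|G_{\alpha j}|\le|t_{\alpha j}-\operatorname{Re}(z+\Sigma_\alpha)|^{-1}$, and for each $\alpha$ the spacing of the $t_{\alpha j}$ is bounded below. It follows that $\Sigma_\alpha\prec1$, and then that $(1+|t_{\alpha j}|)\,G_{\alpha j}\prec1$.

The imaginary part of (12) reads
$$Y_\alpha=1+\sum_\beta\mathcal T_{\alpha\beta}Y_\beta,\qquad Y_\alpha=\frac{\operatorname{Im}(z+\Sigma_\alpha)}{\operatorname{Im}z},\qquad\mathcal T_{\alpha\beta}=\gamma_{\alpha\beta}\sum_j\nu_{\beta j}|G_{\beta j}|^2.\tag{19}$$
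Split the sum over $j$ at $|t_{\beta j}|=\eta^{-C}$, with $C$ large. The outer levels contribute at most $\frac12\max_\beta Y_\beta$. The inner ones contribute $\prec1$, since $|G_{\beta j}|^2Y_\beta=\operatorname{Im}G_{\beta j}/\operatorname{Im}z$. Therefore $Y_\alpha\prec1$.

Extend $G$ by $G_{\alpha j}=1/D_{\alpha j}$ outside the window, and put $M=U^{-2}G$. Then $M\prec1$, and
$$U^2(D-z)=M^{-1}+\langle XMX\rangle+\text{small}.$$
Inside the window this follows from (12), (14) and (17), because the sum in (17) equals $\Sigma_\alpha+\Sigma_\alpha'+\text{small}$. Outside, it follows from $U^2=O(m^{-1/2})$. We obtain a Fock space factorization, of the kind used by Lehner [22]:
$$U^2(D-z)+X_{\rm free}=(1+\mathcal C^*M)\,M^{-1}\,(1+M\mathcal C)+\text{small}.\tag{20}$$

To invert the outer factors, consider the positive map $\Phi(N)=\langle XM^*NMX\rangle$, for which $\|(M\mathcal C)^n\|^2=\|\Phi^n(1)\|$. Equations (17) and (19) give, for some $\Lambda_0\prec1$,
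$$\Phi(1)\le\Lambda_0U^2+\text{small},\qquad\Phi(U^2Y)=U^2(Y-1)+\text{small}.$$
Thus $N=1+\Lambda_0U^2Y$ satisfies $\Phi(N)\le N-\frac12$. Iterating,
$$\|\Phi^n(1)\|\le\|N\|\Big(1-\frac1{2\|N\|}\Big)^n .$$
The Neumann series gives $\|(1+M\mathcal C)^{-1}\|\le4\|N\|^{3/2}\prec1$. The same argument with $M^*$ treats the other factor.

The left side of (20) therefore has an inverse of norm $\prec1$. Since $\mathcal C^*$ annihilates the vacuum, the vacuum expectation of this inverse is $M+\text{small}$.

### E. Return to the sample

Let $P=U^2(D-z)+X$. We apply (3) and (4) to the Hermitian matrix $\left(\begin{smallmatrix}0&P\\P^*&0\end{smallmatrix}\right)$. By Lemma 3 it has $s\prec1$, while $v$ and $\varrho$ are small. Equation (3) with $u=\log^2L$ shows that $\|P^{-1}\|\prec1$ with overwhelming probability.

Take $\tau=m^{-1/100}$, and let $P_\tau$ be the lower left block of the resolvent of this Hermitian matrix at $i\tau$. Then $P_\tau-P^{-1}\prec\tau$ with overwhelming probability, and (4) gives $\langle P_\tau\rangle=M+\text{small}$.

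Resampling one block of $X$ changes $\operatorname{Tr}U^2P_\tau$ by $\prec\tau^{-2}m^{-7/20}$. By the bounded differences inequality, this trace fluctuates by $\prec\tau^{-2}m^{13/40}$, which is $\sqrt m$ times a small quantity. With (15) and (16) we conclude that, with overwhelming probability,
$$\|\mathcal A(z)^{-1}\|\prec1,\qquad\operatorname{Tr}\mathcal A(z)^{-1}=\operatorname{Tr}G+\sqrt m\times\text{small}.\tag{21}$$
This holds simultaneously on any grid of polynomially many admissible points $z$.

Finally we remove the cutoff $F_0$ from (13). A normalized eigenmode satisfies $u_i=K^{-1}F^2u_i+O(\Delta|t_i|)$. By Lemma 2(b), $\|(1-\bar K^{-1}F^2)u_i\|\prec\kappa+\Delta|t_i|$. The multiplier on the left is bounded below for $|p|\ge\kappa$. Hence
$$1-\|F_0u_i\|^2\prec\kappa^2+\Delta^2t_i^2.\tag{22}$$

Suppose that some $t_i$ violates (i). Take a grid point $z=t+i/L$ with $|t-t_i|\le1/L$. By (22), the left side of (13) has norm at least $L/4$. This contradicts (21).

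For (ii), take the imaginary part of the trace of (13). It equals $\sum_i\|F_0u_i\|^2\operatorname{Im}(t_i-z)^{-1}$. For $\Delta|t_i|\le m^{-1/8}$, the weights are $1+\text{small}$. The remaining modes, with or without weights, contribute
$$\prec\Delta^2m^{1/4}\sum_i(1+\omega_i^2/\omega^2)^{-2}=O(\Delta^2m^{7/4})=O(m^{-1/4}),$$
where we used $H\ge-a_0\nabla^2$. Since $G$ is real outside the window, (21) gives (ii) on a fine grid. It extends to all $z$ because the derivatives in $z$ are bounded by a power of $L$. ∎

## VI. Density of vibrational states

We now assume $\xi>0$, which means that the transverse plateau (7) does not vanish.

The gaps of $\mathcal N$ have the same characterization as in the one component case [19]. *A real $t$ lies outside the support of $\mathcal N$ if and only if (12) has a real solution at $z=t$ for which the $2\times2$ matrix $\mathcal T$ has spectral radius less than one.*

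Necessity follows from (19) as $\operatorname{Im}z\to0$. Conversely, the implicit function theorem continues such a solution analytically. The derivatives of $z+\Sigma_\alpha$ form the positive vector $(1-\mathcal T)^{-1}(1,1)^{\mathsf T}$. The continuation thus has $\operatorname{Im}G>0$ just above the axis, and is the solution that defines $\mathcal N$.

### A. Separated bands

Take $\Delta=1/m$, so that the transverse levels have spacing $1+o(1)$. Then
$$\gamma_{TT}\,\nu_{Tj}=2g\,\frac{r_j}{\sqrt m},\qquad g=\frac{\xi^3L^2}{\lambda^5}.\tag{23}$$

Suppose that $L^{2/5+\delta}\le\lambda\le L^{1-\delta}$. All weights $\nu_{\alpha j}$ are then below $L^{-4\delta}$. Let $t$ be farther than $L^{-\delta}$ from every level. The right side of the equation for $\Sigma$ maps the real square $|\Sigma_\alpha|\le L^{-2\delta}$ into itself, with $\mathcal T=O(L^{-2\delta})$. Hence $t$ lies in a gap of $\mathcal N$.

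By part (i) of the theorem, *all eigenfrequencies near $\omega$ lie within a vanishing fraction of a spacing from the levels.* The continuum staircase survives.

### B. Shape and width of a band

Let $L^\delta\le j\le L^{6/5-\delta}$ with $j\not\equiv0,4,7\pmod8$, and let $n=2r_j$. Choose $\omega$ such that $k_T(\omega)=2\pi\sqrt j/L$. We apply the theorem, with $\delta/2$ in place of $\delta$, in the unit $\Delta=m^{1/4}L^{-3/2}$.

In this unit the level spacing is at least of order $L^{5\delta/4}$, and $t_{Tj}\prec\omega^3/\Delta$ is $O(L^{-\delta})$. We call the level *isolated* if all longitudinal levels have $|t_{Lj'}|\ge L^\delta$.

**Corollary 1.** *For an isolated level, put*
$$\Gamma=\omega\,\big(n\,\xi^3/L^3\big)^{1/2}.\tag{24}$$
*On bounded intervals, the counting measure of the numbers $x_i=(\omega_i-\omega)/\Gamma$, divided by $n$, converges in probability to the semicircle $\frac2\pi\sqrt{1-x^2}\,dx$. For every $\epsilon>0$, with overwhelming probability no mode has $1+\epsilon\le|x_i|\le1/\epsilon$.*

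*Proof.* Put $s_0^2=\xi^3\nu_{Tj}$. By the bounds on $r_j$, both $s_0$ and $1/s_0$ are $L^{o(1)}$. For $z=s_0z'$ with $z'$ fixed, the bound of Sec. V D gives $|\Sigma_\alpha|\le L^{o(1)}$. The other levels then contribute at most $L^{o(1)-\delta}$ to $\Sigma_\alpha$, and a negligible amount to the transform of $\mathcal N$.

Therefore $s_0G_{Tj}$ tends to the solution of $G_{\rm sc}=-1/(z'+G_{\rm sc})$, which is the transform of the semicircle on $[-2,2]$. Part (ii) gives the convergence, since $t_i/s_0=2x_i(1+o(1))$.

For real $z'$ with $|z'|\ge2+\epsilon$, the limiting equation has a real solution at which $\mathcal T$ has eigenvalues $0$ and $G_{\rm sc}^2<1$. By the implicit function theorem, this solution persists when the other levels are restored. The gap criterion and part (i) exclude the outliers. ∎

If a longitudinal level falls on the transverse one, the theorem still applies, and (12) gives the mixed line shape.

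### C. Closing of the gaps

We return to $\Delta=1/m$, and write $w=z+\Sigma_T$. By (19), $\mathcal T_{TT}<1$ both above the real axis and in every gap. Explicitly,
$$2g\sum_j\frac{r_j/\sqrt m}{|t_{Tj}-w|^2}<1.\tag{25}$$
Keep two adjacent terms and minimize over real $w$ between them. A gap separating the levels $j$ and $j+1$ then requires
$$2g\,\big(r_j^{1/3}+r_{j+1}^{1/3}\big)^3\le(1+o(1))\sqrt m .$$

**Corollary 2.** *Let $\epsilon>0$ and $(\eta L)^{2/5}\le\lambda\le L^{2/5-\epsilon}$. With overwhelming probability, every $t$ with $|t|\le1/(2\eta)$ lies within $\eta^{1/3}$ of some $t_i$. No gap of a finite fraction of the level spacing remains.*

*Proof.* Let $|z|\le1/\eta$ and $\operatorname{Im}z\ge\eta$. Since $w\prec1$, the window contains a level $j\equiv1\pmod4$ within distance 3 of $\operatorname{Re}w$. For such levels $gr_j/\sqrt m\to\infty$, so (25) forces $\operatorname{Im}w\ge1$.

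Summing the Lorentzians $\operatorname{Im}G_{Tj}$ over $j\equiv1\pmod4$ gives the lower bound in
$$m^{1/2-o(1)}\le\operatorname{Im}\int\frac{d\mathcal N(t')}{t'-z}\le m^{1/2+o(1)}\Big(1+\frac1{\operatorname{Im}z}\Big).$$
The upper bound follows by summing over all levels. By (ii), the same bounds hold for $I(z)=\sum_i\operatorname{Im}(t_i-z)^{-1}$.

If no $t_i$ were within $\eta^{1/3}$ of $t$, we would have
$$I(t+i\eta)\le2\eta^{2/3}I(t+i\eta^{1/3})\le\eta^{1/3}m^{1/2+o(1)},$$
contrary to the lower bound. ∎

Together with Sec. VI A, this shows that the exponent $2/5$ is sharp. At the crossover the coupling is $g=(\xi^{3/5}L^{2/5}/\lambda)^5$, and the criterion on $\mathcal T$ decides each individual gap of $\mathcal N$.

For orientation only, one may drop the longitudinal levels and replace $r_j$ by its mean $2\pi\sqrt m$. The criterion becomes $4\pi^3g<\sin^2\pi(w-t_{Tj})$, and the gaps close at $\lambda\approx2.6\,\xi^{3/5}L^{2/5}$. The true threshold varies from gap to gap with the $r_j$.

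## VII. Conclusion

The connection between non-affine displacements and vibrations proposed in Ref. [2] takes an exact form. The plateaus (7) of the non-affine field are the couplings of Eq. (12). Given the positions of the levels, this equation fixes the shapes and widths of the bands and the gaps between them, at any disorder strength. It contains the scaling laws of Ref. [5], supplies the constant in the width, and remains valid where neighboring bands merge.

The two spectral tests of Ref. [2] turn out to measure different things. The centers of isolated bands follow a dispersion relation that does not depend on $L$, in line with the data collapse reported there. The survival of the gaps is not set by a material length alone, since the shortest wave length with a discrete spectrum grows as $\xi^{3/5}L^{2/5}$.

The proof is asymptotic in $L$, and it assumes short ranged disorder and uniform stability. A quenched Lennard-Jones glass has soft quasilocalized modes and long ranged stress correlations, and the theorem does not cover it. Nor does it reach the boson peak, whose frequency stays finite as $L$ grows. For such glasses, Eqs. (7), (12) and (24) are predictions that can be tested without a fitted width, using the two measurements already made in Ref. [2].

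## References

1. A. Tanguy, J. P. Wittmer, F. Leonforte and J.-L. Barrat, Phys. Rev. B **66**, 174205 (2002).
2. F. Leonforte, R. Boissière, A. Tanguy, J. P. Wittmer and J.-L. Barrat, Phys. Rev. B **72**, 224206 (2005); arXiv:cond-mat/0505610.
3. B. A. DiDonna and T. C. Lubensky, Phys. Rev. E **72**, 066619 (2005).
4. C. E. Maloney, Phys. Rev. Lett. **97**, 035503 (2006).
5. E. Bouchbinder and E. Lerner, New J. Phys. **20**, 073022 (2018); arXiv:1801.05170.
6. A. Moriel *et al.*, J. Chem. Phys. **151**, 104503 (2019); arXiv:1905.03378.
7. G. Kapteijns, E. Bouchbinder and E. Lerner, Phys. Rev. E **104**, 035001 (2021); arXiv:2106.12613.
8. A. Gloria and F. Otto, arXiv:1510.08290.
9. S. Armstrong, T. Kuusi and J.-C. Mourrat, Invent. Math. **208**, 999 (2017).
10. M. Duerinckx, A. Gloria and F. Otto, Commun. Math. Phys. **377**, 259 (2020).
11. M. Duerinckx, arXiv:2104.09416.
12. M. Duerinckx, A. Gloria and M. Ruf, arXiv:2303.07684; A. Benoit and A. Gloria, arXiv:1701.08600.
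13. A. Black, R. Drogin and F. Hernández, arXiv:2506.06468.
14. A. S. Bandeira, M. T. Boedihardjo and R. van Handel, Invent. Math. **234**, 419 (2023); arXiv:2108.06312.
15. T. Brailovskaya and R. van Handel, Geom. Funct. Anal. **34**, 1734 (2024); arXiv:2201.05142.
16. C. L. Siegel, Acta Arith. **1**, 83 (1935); see also J. Bourgain and Z. Rudnick, arXiv:1105.0018, Sec. 2.
17. W. Duke, Invent. Math. **92**, 73 (1988); W. Duke and R. Schulze-Pillot, Invent. Math. **99**, 49 (1990).
18. V. Jarník, Math. Z. **24**, 500 (1926).
19. L. A. Pastur, Theor. Math. Phys. **10**, 67 (1972); P. Biane, Indiana Univ. Math. J. **46**, 705 (1997).
20. J. W. Helton, R. Rashidi Far and R. Speicher, Int. Math. Res. Not. **2007**, rnm086.
21. J. A. Tropp, Found. Comput. Math. **12**, 389 (2012).
22. F. Lehner, Amer. J. Math. **121**, 453 (1999).
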